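\documentclass{amsproc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Om{\Omega}
\def\ve{\varepsilon}
\def\cM{\mathcal{M}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cJ{\mathcal{J}}
\def\wt{\widetilde}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Extremals of the Sobolev inequality in convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every bounded convex domain $\Om\subset\R^2$ and all exponents $1<p<q<p^*$, the extremal $u$ of the Sobolev embedding $W^{1,p}_0(\Om)\subset L^q(\Om)$ is unique up to a constant factor, and that $|u|^{-(q-p)/p}$ is convex.
\end{abstract}
\maketitle

\section{Introduction.}

Whether a sharp Sobolev inequality has only one optimizer is a basic question in the calculus of variations. Let $\Om\subset\R^n$ be a bounded domain, $1<p<\infty$ and $1\le q<p^*$, where $p^*=np/(n-p)$ if $p<n$ and $p^*=\infty$ otherwise. An \emph{extremal} is a minimizer of
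\[
\|\nabla u\|_{L^p(\Om)}\big/\|u\|_{L^q(\Om)},\qquad u\in W^{1,p}_0(\Om)\setminus\{0\}.
\]
For $q\le p$, a convexity argument shows that any two extremals are proportional \cite{IO}. For $q>p$ this depends on the shape of $\Om$: it holds in balls, and it can fail in annuli and in dumbbells, see \cite{BL,Da}. Two of the main results in this range are the following.

\begin{theorem}[Lin \cite{Lin}; see \cite{BF} for non-smooth domains]\label{lin}
If $\Om\subset\R^2$ is convex and $p=2<q$, then the extremal is unique up to a constant factor.
\end{theorem}

\begin{theorem}[Brasco--Lindgren \cite{BL}]\label{bl}
If $\Om\subset\R^n$ is smooth and $p>2$, then there is $\bar q>p$ such that the extremal is unique up to a constant factor for $p<q<\bar q$.
\end{theorem}

At the other end of the range, Hynd and Lindgren \cite{HL} proved uniqueness in convex domains for $p>n$ and $q=\infty$. To our knowledge, the problem of extending Theorem~\ref{lin} to $p\ne2$ has remained open; see \cite{BL} for a discussion of the uniqueness question. The obstacle is that Lin's proof linearizes the Euler--Lagrange equation, and for $p\neq 2$ this equation degenerates on a critical set whose structure is not known in advance. We solve the problem for all exponents, with no regularity assumption on the boundary.

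\begin{theorem}\label{main}
Let $\Om\subset\R^2$ be a bounded convex domain and $1<p<q<p^*$. Then:
\begin{enumerate}
\item All extremals are multiples of a single positive function $u$.
\item The function $u^{-(q-p)/p}$ is convex.
\item Its gradient is an analytic diffeomorphism from $\{u<\max u\}$ onto $\R^2\setminus\{0\}$.
\item Every isometry of $\R^2$ that preserves $\Om$ also preserves $u$.
\end{enumerate}
\end{theorem}

Item (1) says that the Dirichlet problem for $-\Delta_pu=u^{q-1}$ in $\Om$ has exactly one positive solution of least energy. We make no claim about solutions of higher energy or about dimensions $n\geq 3$. For $p=2$, item (2) goes back to \cite{Lin}; related concavity results appear in \cite{CF,Ko,LV,Sa}.

Our approach comes from the classification of constant mean curvature spheres in homogeneous three-spheres by Meeks, Mira, P\'erez and Ros \cite{MMPR}, which builds on work of Daniel and Mira \cite{DM}. Those authors use the three Jacobi functions supplied by a simply transitive group to show that the left invariant Gauss map of an index-one sphere is a diffeomorphism. They continue index-one spheres in a parameter, and they prove uniqueness by comparing two spheres at points with the same Gauss image. Our problem has a similar structure. The graph of $u^{-(q-p)/p}$ lies in the upper half-space, where the group of horizontal translations and homotheties acts simply transitively and preserves the equation. The left invariant Gauss map of this graph is the gradient in item (3).

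The boundary and the degeneracy require other arguments. In place of the quadratic differential of \cite{DM,MMPR}, we show that matching two solutions by their Gauss maps produces a \emph{subsolution} of the Jacobi equation (Proposition~\ref{match}). This yields a nodal domain theorem for the difference of two extremals. We also borrow from \cite{Lin} the idea of counting sign changes along $\partial\Om$, from Alvarez, Lasry and Lions \cite{ALL} the use of convex envelopes, and from Kohn and Sternberg \cite{KS} the approximation by local minimizers.

The proof runs as follows. In Section~\ref{sec:gauss} we study the Gauss map of solutions that satisfy item (2). In Section~\ref{sec:index} we regularize the equation without destroying its symmetry group. We prove that all index-one solutions of the new equation satisfy item (2), by deforming the domain to a disk. In Section~\ref{sec:limits} we pass to the limit and obtain item (2) for \emph{every} extremal. In Section~\ref{sec:proof} we show that the difference of two normalized extremals has at most two nodal domains. The Pohozaev identities then force their gradients to agree on a boundary arc, and unique continuation finishes the proof.

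\section{Background material on ground states.}

From now on, $\Om\subset\R^2$ is a bounded convex domain containing the origin, $d$ is the distance to $\partial\Om$, and $n$ is the outer unit normal. We fix $1<p<q<p^*$ and put
\[
\alpha=\frac{p}{q-p},\qquad m=\alpha q=(\alpha+1)p .
\]
The condition $q<p^*$ is equivalent to $m>2$.

\subsection{Regularity.}
Every extremal is a multiple of a positive extremal solving $-\Delta_pu=u^{q-1}$, which we call a \emph{ground state}. Let $\cM\neq\emptyset$ be the set of ground states. The number $M_0=\int u^q=\int|\nabla u|^p$ does not depend on $u\in\cM$.

The following facts are standard consequences of \cite{LU,To} and of comparison with one-dimensional barriers in half-planes. Ground states are $C^1$ in $\Om$ and analytic where $\nabla u\ne0$. They satisfy
\begin{equation}\label{lip}
u\le Cd,\qquad |\nabla u|\le C
\end{equation}
with a uniform constant. The set $\cM$ is compact in $L^q$. Convergence in $\cM$ implies $C^1_{\rm loc}$ convergence, and $C^2$ convergence on compact sets where the limit has no critical points.

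We also need a theorem of Cianchi and Maz'ya \cite{CM}: if $\Om$ is bounded and convex, $u\in W^{1,p}_0(\Om)$ and $\Delta_pu\in L^2(\Om)$, then
\begin{equation}\label{cm}
|\nabla u|^{p-2}\nabla u\in W^{1,2}(\Om).
\end{equation}

\subsection{The invariant equation.}\label{sec:inv}
To a positive function $v$ we associate
\[
V=\alpha v^{-1/\alpha},\qquad\text{so that}\quad \nabla V=-v^{-q/p}\nabla v .
\]
Likewise $U$ is associated to $u$, and so on. We call $v$ \emph{power concave} if $V$ is convex. Given a convex function $F$ on $\R^2$ with $F(0)<0$, let
\[
\cE(v)=\int_\Om v^qF(\nabla V)=\alpha^m\int_\Om V^{-m}F(\nabla V).
\]
The Euler--Lagrange equation of $\cE$ is
\begin{equation}\label{eq}
\dv DF(\nabla V)=\frac{f(\nabla V)}{V},\qquad f(\xi)=m\big(\xi\cdot DF(\xi)-F(\xi)\big)>0 .
\end{equation}
Ground states solve \eqref{eq} for $F=F_0$, where $F_0(\xi)=|\xi|^p/p-1/q$.

Wherever $F$ is smooth at $\nabla V$, the linearization of \eqref{eq} is the \emph{Jacobi operator}
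\[
\cJ\eta=V^m\dv\big(V^{-m}D^2F\,\nabla\eta\big)+V^{-2}f\eta .
\]
Here and below, $D^2F$ and $f$ are evaluated at $\nabla V$. Up to the factor $\alpha^m$, the second variation of $\cE$ under compactly supported variations of $V$ is
\[
Q(\psi,\eta)=\int_\Om V^{-m}\big(D^2F\,\nabla\psi\cdot\nabla\eta-V^{-2}f\psi\eta\big).
\]
Suppose that a solution $v$ is a local minimizer of $\cE$ under the single constraint that $\int v^q$ is fixed. Then $Q$ cannot be negative definite on a two-dimensional space of variations along which $\cE$ is $C^2$.

Equation \eqref{eq} is invariant under $V\mapsto tV((x-a)/t)$ for $t>0$, $a\in\R^2$. Therefore
\begin{equation}\label{killing}
z=cV+(y-cx)\cdot\nabla V\quad\text{satisfies}\quad\cJ z=0,\qquad c\in\R,\ y\in\R^2 .
\end{equation}

\subsection{Two planar lemmas.}
The first lemma is a version for non-smooth domains of an argument in \cite{Lin}.

\begin{lemma}\label{sign}
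Let $w\in C(\Om)$ be such that each of $\{w>0\}$, $\{w<0\}$ is connected or empty. Let $\rho\in L^\infty(\partial\Om)$, and suppose that for a.e. $x$ with $\rho(x)\ne0$, $w(rx)$ has the sign of $\rho(x)$ for all $r<1$ close to $1$. If
\[
\int_{\partial\Om}\rho\,(x-y)\cdot n=0\qquad\text{for all }y\in\R^2,
\]
then $\rho=0$ a.e. on some non-empty open arc of $\partial\Om$.
\end{lemma}

\begin{proof}
If $\rho$ does not change sign, take $y=0$. Otherwise, discard the null set where the sign hypothesis fails. Any two points of $\{\rho>0\}$ are the end points of a curve in $\{w>0\}$, and similarly for the negative sign. By the Jordan curve theorem, $\{\rho>0\}$ and $\{\rho<0\}$ do not interlace. So $\partial\Om$ splits into two arcs $\Gamma_\pm$ with $\pm\rho\ge0$ on $\Gamma_\pm$.

The point $n/(x\cdot n)$ runs once, weakly monotonically, around the boundary of the polar body of $\Om$. As this body is convex, there is a non-zero affine function $\ell$ with $\pm\ell(n/(x\cdot n))\ge0$ on $\Gamma_\pm$. Write
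\[
\omega=(x\cdot n)\,\ell\big(n/(x\cdot n)\big)=(cx-y)\cdot n,\qquad (c,y)\ne(0,0).
\]
Then $\rho\omega\ge0$, and $\int\rho\omega=0$ by linearity. Hence $\rho\omega=0$ a.e.

The identities $\int\omega=2c|\Om|$ and $\int(y\cdot n)(y\cdot x)=|y|^2|\Om|$ show that $\omega$ does not vanish a.e. Thus $\omega\neq0$ at some point where $\partial\Om$ is differentiable. By convexity, $n$ is continuous at that point, so $\omega\ne0$ a.e. on an arc around it.
\end{proof}

Let $J$ denote the rotation of angle $\pi/2$.

\begin{lemma}\label{ucp}
Let $w,\wt w\in W^{1,2}(D)$ be continuous on a bounded planar domain $D$. Suppose $\nabla\wt w=JA\nabla w$, where $A(x)$ is symmetric, positive definite and $|A|+|A^{-1}|\in L^1(D)$. If $w$ vanishes on a non-empty open set, then $w\equiv0$.
\end{lemma}

\begin{proof}
The map $g=(w,\wt w)$ satisfies $|Dg|^2\le K\det Dg$ with $K=|A|+|A^{-1}|$. By a theorem of Iwaniec and \v{S}ver\'ak \cite{IS}, a planar $W^{1,2}$ map satisfying such an inequality with $K\in L^1$ is either constant, or open and discrete. Here $g$ is not open.
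\end{proof}

\section{The Gauss map of power concave solutions.}\label{sec:gauss}

We call $\nabla V\colon\Om\to\R^2$ the \emph{Gauss map} of $v$. As in Step~1 of the proof of \cite[Theorem~4.1]{MMPR}, a singular point of the Gauss map produces a Jacobi function with a double zero. This gives a short proof of a constant rank theorem in the style of \cite{CF}.

\begin{lemma}\label{rank}
Let $V\in C^1(\Om)$ be a positive convex solution of \eqref{eq} that tends to $\infty$ at $\partial\Om$, and let $\cC$ be its set of minimum points.
\begin{enumerate}
\item If $F$ is smooth with $D^2F>0$, then $D^2V>0$ on $\Om$.
\item If $F=F_0$, then $D^2V>0$ on $\Om\setminus\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\cC$ is compact and convex, the set under consideration is connected in both cases, and $V$ is smooth on it. Suppose $D^2V(x_0)e=0$ with $e\ne0$. In \eqref{killing} take $c=-e\cdot\nabla V(x_0)/V(x_0)$ and $y=e+cx_0$. Since $\nabla z=D^2V(y-cx)$, both $z$ and $\nabla z$ vanish at $x_0$.

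If $z\equiv0$, evaluation on $\partial\cC$ gives $c=0$. Then $e\cdot\nabla V\equiv0$, which is impossible since $V$ blows up at $\partial \Om$. So, by unique continuation, the Taylor expansion of $z$ at $x_0$ starts with a non-zero homogeneous polynomial $P$ of degree $k\ge2$. It solves $F_{ij}(\nabla V(x_0))P_{ij}=0$. In particular $P$ is not a function of one variable, so $e\cdot\nabla P$ is a non-zero homogeneous solution of degree $k-1\geq 1$, and it changes sign. But $e\cdot\nabla P$ is the leading term at $x_0$ of
\[
(y-cx)\cdot\nabla z=D^2V(y-cx)\cdot(y-cx)\ge0,
\]
a contradiction.
\end{proof}

For the rest of this section, $F=F_0$ and $u$ is a power concave ground state. The operator $\cJ$, the form $Q$ and the set $\cC$ refer to $U$. By \eqref{eq}, $\cC$ has empty interior, so it is a point or a segment.

Since $U$ is convex and blows up at $\partial\Om$, its Gauss map is proper and onto $\R^2$. By Lemma~\ref{rank},
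\begin{equation}\label{diffeo}
\nabla U\colon\Om\setminus\cC\to\R^2\setminus\{0\}\quad\text{is an analytic diffeomorphism.}
\end{equation}
Its inverse is the gradient of the Legendre transform $U^*(\xi)=\max_x(\xi\cdot x-U(x))$, which is therefore analytic on $\R^2\setminus\{0\}$. If $h_\Om$ is the support function of $\Om$, then $rh_\Om-\sup_{r\Om}U\le U^*\le h_\Om$ for $0<r<1$. Hence
\begin{equation}\label{asym}
U^*(\xi)=h_\Om(\xi)+o(|\xi|)\qquad\text{as }|\xi|\to\infty .
\end{equation}

Let $\sigma=DF(\nabla U)$. Since $D^2U\ge0$, equation \eqref{eq} gives
\begin{equation}\label{hess}
|D\sigma|\le C|\nabla U|^{p-2}|D^2U|\le C'f(\nabla U)/U\qquad\text{on }\Om\setminus\cC .
\end{equation}
Convexity also gives $D^2U\in L^1_{\rm loc}(\Om)$. As $\nabla U$ is continuous across $\cC$, it follows that $\nabla U\in W^{1,1}_{\rm loc}(\Om)$ and that $\sigma$ is locally Lipschitz in $\Om$. The function $\dv\sigma=f(\nabla U)/U$ is locally Lipschitz too, because $|\nabla U|^p=|\sigma|^{p/(p-1)}$.

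We now compare two solutions at points with the same Gauss image.

\begin{proposition}\label{match}
Let $v\ne u$ be a second power concave ground state. Put $G=V^*-U^*$ and $\psi=G\circ\nabla U$, and let $h=\cJ\psi$ on $\Om\setminus\cC$. Then:
\begin{enumerate}
\item $h\ge0$, and $h>0$ on a dense set.
\item For every continuous, compactly supported $\eta\in W^{1,1}(\Om)$ with $\eta\geq 0$,
\[
Q(\psi,\eta)\le-\int_\Om U^{-m}h\eta .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{killing}, $U^*\circ\nabla U=x\cdot\nabla U-U$ and the partial derivatives $U_k$ are Jacobi functions. Hence, for any smooth $\gamma$,
\[
\cJ(\gamma\circ\nabla U)=\tr\big(D^2F\,D^2U\,D^2\gamma\,D^2U\big)+U^{-2}f\,(\gamma-\xi\cdot D\gamma),\qquad\xi=\nabla U .
\]
Fix $x\in\Om\setminus\cC$, and let $x'$ be the point with $\nabla V(x')=\nabla U(x)=\xi$. Put $A=D^2U(x)$, $B=D^2V(x')$ and $t=V(x')/U(x)$. For $\gamma=V^*$ we have $D^2\gamma=B^{-1}$ and $\gamma-\xi\cdot D\gamma=-tU(x)$. The equations for $U$ and $V$ read
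\[
\tr(D^2F\,A)=f/U(x)=t\tr(D^2F\,B).
\]
Therefore
\[
h(x)=\tr\big(D^2F\,AB^{-1}A\big)-tf/U(x)=\tr\big(D^2F\,(A-tB)B^{-1}(A-tB)\big)\ge0 .
\]

Suppose $h=0$ on an open set. Then $D^2V^*=tD^2U^*$ on some disk in the $\xi$-plane. As functions of $\xi$, $V(x')$ and $U(x)$ have gradients $D^2V^*\xi$ and $D^2U^*\xi$, so their ratio $t$ is constant on this disk. By analyticity, $V^*-tU^*$ is affine on $\R^2$. By \eqref{asym}, $t=1$ and $V^*-U^*$ is constant. Thus $x'=x$ and $V=U$, contrary to the hypothesis. This proves (1).

The vector field $Y=D^2F\,\nabla\psi=G_k(\nabla U)\,\partial_k\sigma$ is locally bounded in $\Om$. To prove (2), it suffices to show that the distribution $\dv Y$ is bounded below by its pointwise value on $\Om\setminus\cC$. Indeed, this gives (2) for smooth $\eta$, and the general case follows by mollification.

The field $\partial_k\sigma$ and its divergence are locally bounded, and $\nabla U$ is continuous and in $W^{1,1}_{\rm loc}$. So, for smooth $\gamma$, the product rule holds in the distributional sense on all of $\Om$:
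\[
\dv\big(\gamma_k(\nabla U)\,\partial_k\sigma\big)=\gamma_k(\nabla U)\,\partial_k\dv\sigma+\tr\big(D^2F\,D^2U\,D^2\gamma\,D^2U\big).
\]
Take for $\gamma$ mollifications of the convex function $V^*$. The last term is then non-negative. By dominated convergence and Fatou's lemma, $\dv(V^*_k(\nabla U)\partial_k\sigma)$ is bounded below by its pointwise value. On the other hand, $U^*_k(\nabla U)=x_k$ is smooth, so $\dv(U^*_k(\nabla U)\partial_k\sigma)$ equals its pointwise value. Subtracting gives the claim.
\end{proof}

\section{Index-one solutions of the regularized equation.}\label{sec:index}

Given $\ve>0$, modify $|\xi|^p/p$ inside $\{|\xi|<\ve\}$ to get a smooth radial function $|\xi|^p/p+g_\ve(\xi)$ with positive definite Hessian. Then $|g_\ve|+|\xi||Dg_\ve|\le2\ve^p$. In this section we fix
\begin{equation}\label{reg}
F(\xi)=|\xi|^p/p+g_\ve(\xi)-\lambda,\qquad \tfrac1{2q}\le\lambda\le\tfrac2q ,
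\end{equation}
with $\ve$ small in terms of $p,q$. A \emph{solution} is a positive $v\in C^\infty(\Om)\cap C(\overline\Om)$ that vanishes on $\partial\Om$ and for which \eqref{eq} holds. It has \emph{index at most one} if $Q$ is not negative definite on any two-dimensional subspace of $C^\infty_0(\Om)$.

\begin{theorem}\label{index}
Suppose $\partial\Om$ is smooth with positive curvature. Then every solution $v$ of index at most one satisfies $D^2V>0$ in $\Om$.
\end{theorem}

\begin{proof}
The proof has five steps.

\medskip
\noindent{\bf Step 1:} \emph{Every solution lies in $C^{2,\beta}(\overline\Om)$ for some $\beta>0$, and satisfies $v\ge c\,d$ with $c>0$. The estimates depend only on $F$, on the geometry of $\Om$ and on an upper bound for $\int v^q$.}

Equation \eqref{eq} can be written as
\[
F_{ij}(\xi)\,v_{ij}=-\alpha^{-1}v^{1+2/\alpha}\big(f(\xi)-(\alpha+1)D^2F(\xi)\xi\cdot\xi\big),\qquad\xi=\nabla V .
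\]
The last factor is constant for $|\xi|\ge\ve$. The eigenvalues of $D^2F$ are comparable to $(1+|\xi|)^{p-2}$, and $(1+|\xi|)^{2-p}\le1+|\xi|$. So $v$ solves a uniformly elliptic linear equation
\[
a^{ij}v_{ij}+b\cdot\nabla v+c_0v=0,\qquad |b|\le Cv^{1/\alpha},\quad|c_0|\le Cv^{2/\alpha}.
\]
Apply the local maximum principle \cite[Theorem~9.26]{GT} in a disk of radius $(\max v)^{-1/\alpha}$ around a maximum point. It gives $(\max v)^{(m-2)/\alpha}\le C\int v^q$. Also $\max v\ge c$, since for small $b,c_0$ the maximum principle would force $v\equiv0$.

The estimates of Nirenberg and Krylov \cite[Theorems~12.4 and~9.31]{GT} now bound $v$ in $C^{1,\beta}(\overline\Om)$. Harnack's inequality and Hopf's barrier give $v\ge c\,d$. Consequently $|\nabla v|\ge c$ and $|\nabla V|>\ve$ in a fixed neighborhood of $\partial\Om$. There, the equation is $-\Delta_pv=q\lambda v^{q-1}$. Schauder theory completes Step~1, with $\beta<q-1$.

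\medskip
We will use the linearized operator in the variable $v$, whose variations are $\varphi=-v^{q/p}\eta$. It has the form $L=\dv(A\nabla\,\cdot\,)+c_1$, where $A\in C^{1,\beta}(\overline\Om)$ is uniformly elliptic. Near $\partial\Om$ we have $A=D^2F_0(\nabla v)$, and $c_1$ is a constant multiple of $v^{q-2}$.

By Hardy's inequality, $-L$ has discrete Dirichlet spectrum $\mu_1<\mu_2\le\cdots$, which depends continuously on $v$ and on the domain. Hardy's inequality and elliptic regularity also show that the eigenfunctions lie in $C^{2,\beta}(\overline\Om)$. Index at most one means $\mu_2\ge0$. The Jacobi functions \eqref{killing} become $(y-cx)\cdot\nabla v-c\alpha v$.

\medskip
\noindent{\bf Step 2:} \emph{If $\mu_2\ge0$, then $L$ has trivial Dirichlet kernel. In particular, $\mu_2>0$.}

We follow \cite{Lin}. Let $\varphi\not\equiv0$ be in the kernel. It is a first or second eigenfunction. By Courant's theorem and the strong maximum principle, each of $\{\varphi>0\}$, $\{\varphi<0\}$ is connected or empty. Green's formula for $\varphi$ and $(x-y)\cdot\nabla v+\alpha v$ gives
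\[
\int_{\partial\Om}|\nabla v|^{p-1}\,\partial_n\varphi\;(x-y)\cdot n=0\qquad\text{for all }y\in\R^2 .
\]
By Lemma~\ref{sign}, $\partial_n\varphi=0$ on an arc.

Near a point of this arc, some directional derivative $z=e\cdot\nabla v$ is positive up to the boundary. The quotient $w=\varphi/z$ solves $\dv(z^2A\nabla w)=0$ with zero Cauchy data. Extend $w$ and its stream function by zero across the arc. By Lemma~\ref{ucp}, $\varphi$ vanishes on an open subset of $\Om$. Hence $\varphi\equiv0$, a contradiction.

\medskip
\noindent{\bf Step 3:} \emph{Let $B$ be the unit disk and $\Om_t=(1-t)B+t\Om$. There is a family of solutions $v_t$ on $\Om_t$, $t\in[0,1]$, continuous in $C^2$ up to the boundary, with $v_1=v$ and $\mu_2>0$.}

Each $\partial\Om_t$ is smooth with positive curvature. Identify the closed domains by a smooth family of diffeomorphisms. Consider the open set of positive $C^{2,\beta}$ functions with zero boundary values and non-zero normal derivative. The Euler--Lagrange operator is a smooth map from this set to $C^{0,\beta}$, as one sees by writing $v^{q-1}=d^{q-1}(v/d)^{q-1}$ near the boundary. Its differential $L$ is Fredholm of index zero.

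By Step~2 and the implicit function theorem, each solution with $\mu_2\ge0$ lies on a unique local branch, along which $\mu_2>0$. The condition $\mu_2\geq 0$ passes to limits. By Step~1, after decreasing $\beta$, the branch through $v$ therefore extends to $[0,1]$ provided that $M=\int v_t^q$ stays bounded.

Let $N=\int|\nabla v_t|^p$. Differentiating $\cE(sv_t)$ at $s=1$ gives
\begin{equation}\label{nehari}
\int v_t^q\,(mF-\xi\cdot DF)=0,\qquad\text{and so}\qquad\alpha N=\big(m\lambda+O(\ve^p)\big)M .
\end{equation}
It also gives $m\,\cE(v_t)=N+O(\ve^p)M$. Thus $M$, $N$ and $\cE(v_t)$ are comparable. Since $v_t$ is critical, only the diffeomorphisms contribute to $\frac d{dt}\cE(v_t)$. Hence
\[
\big|\tfrac d{dt}\cE(v_t)\big|\le C(M+N)\le C'\cE(v_t),
\]
and Gronwall's lemma bounds $M$.

\medskip
\noindent{\bf Step 4:} \emph{The set of $t\in[0,1]$ such that $D^2V_t>0$ on $\Om_t$ is open and closed.}

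It is closed by Lemma~\ref{rank}. For openness, we use Korevaar's observation \cite{Ko} about
\[
D^2V=v^{-q/p}\Big(-D^2v+\frac qp\,\frac{\nabla v\otimes\nabla v}v\Big).
\]
Along the boundary, the tangential entry of $-D^2v$ is $|\nabla v|$ times the curvature, so it is positive. The other entries of $D^2v$ are bounded, while $|\nabla v|^2/v\to\infty$. So $D^2V_t>0$ in a neighborhood of $\partial\Om_t$ of uniform width. Away from the boundary, $C^2$ continuity applies.

\medskip
\noindent{\bf Step 5:} \emph{$D^2V_0>0$ on the disk $B$.}

The angular derivative of $v_0$ is in the Dirichlet kernel of $L$, so $V=V_0$ is radial by Step~2. Viewing $F$ and $f$ as even functions of one variable, \eqref{eq} becomes
\[
F''(V')V''+F'(V')/r=f(V')/V .
\]
Thus $V''>0$ near $r=0$, and also near $r=1$ by Step~4. The Jacobi function $z=V-rV'$ satisfies $z(0)>0$ and $z'=-rV''$. At a zero of $V''$, differentiating the equation gives
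\[
F''(V')\,V'''=\frac{f(V')\,z}{rV^2}.
\]
Moreover $z\ne0$ at such a point, because $z'=0$ there and $z$ is a non-trivial solution of a linear second order ODE.

Suppose $V''<0$ on a maximal interval $(r_0,r_1)$. Then $z(r_0)<0<z(r_1)$. So $z$ has two nodal domains with compact closure in $B$, which contradicts $\mu_2>0$. Hence $V$ is convex, and Lemma~\ref{rank} completes Step~5. Steps 3, 4 and 5 prove the theorem.
\end{proof}

\section{Limits of index-one solutions.}\label{sec:limits}

We return to $F=F_0$ and to an arbitrary bounded convex domain. Let $\cM_c\subset\cM$ be the set of power concave ground states. It is clearly closed.

\begin{lemma}\label{open}
$\cM_c$ is open in $\cM$.
\end{lemma}

\begin{proof}
Let $v\in\cM$, and let $\wt V$ be the convex envelope of $V$. By \eqref{lip} and the convexity of $d^{-1/\alpha}$, we have $\wt V\ge c\,d^{-1/\alpha}$ with $c>0$ independent of $v$. We first show, by the method of \cite{ALL}, that $\wt V\in C^1(\Om)$ and
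\begin{equation}\label{super}
\dv DF(\nabla\wt V)\le f(\nabla\wt V)/\wt V\qquad\text{weakly in }\Om .
\end{equation}

Each $x\in\Om$ is a convex combination $\sum\theta_ix_i$ of points where one affine minorant touches $V$, and $\wt V(x)=\sum\theta_iV(x_i)$. Put $t_i=V(x_i)/\wt V(x)$. Then $\sum\theta_it_i=1$, so
\[
\wt V(x+y)\le\sum\theta_iV(x_i+t_iy)
\]
for small $y$, with equality at $y=0$. It follows that $\wt V$ is $C^1$, with $\nabla\wt V(x)=\nabla V(x_i)$.

Let $\wt\cC$ be the minimum set of $\wt V$. If $x$ stays in a compact subset of $\Om\setminus\wt\cC$, then the $x_i$ stay in a compact subset of $\{\nabla V\ne0\}$. So $\wt V$ is locally $C^{1,1}$ outside $\wt\cC$, and almost everywhere there
\[
\tr(D^2F\,D^2\wt V)\le\sum\theta_it_i^2\,\frac f{V(x_i)}=\frac f{\wt V}.
\]
To extend this inequality across $\wt\cC$, cut off the test function at distance of order $\delta$ from this convex set. The cut-off varies on a set of area $O(\delta)$, where $DF(\nabla\wt V)=o(1)$. So the error tends to zero. As $f>0$, this proves \eqref{super}.

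Now fix $u\in\cM_c$. The function $z=U-x\cdot\nabla U=-U^*(\nabla U)$ is positive on $\cC$ and tends to $-\infty$ at $\partial\Om$. Choose $\min U<a<b$ so that $z>0$ on $D_-=\{U\le a\}$ and $z<0$ on $D_+=\{U\ge b\}$.

Write $U^t(x)=tU(x/t)$, so that $\partial_tU^t(x)=z(x/t)$. Choose $\tau>1$ such that this derivative is negative for $x\in D_+$, $t\in[1,\tau]$, and is defined and positive for $x\in D_-$, $t\in[1/\tau,1]$. If $v\in\cM$ is close enough to $u$, then:
\begin{enumerate}
\item[(i)] $\wt V=V$ on $\{a\le U\le b\}$.
\item[(ii)] $V^\tau<\wt V$ on $D_+$, and $V^{1/\tau}<\wt V$ on $D_-$.
\item[(iii)] $V^t<V$ on $\{U=b\}$ for $t\in(1,\tau]$, and on $\{U=a\}$ for $t\in[1/\tau,1)$.
\end{enumerate}
Indeed, $D^2U>0$ on the compact set in (i). So the tangent plane of $V$ at a point of this set lies below $V$ nearby, by $C^2$ closeness. It lies below $V$ elsewhere by $C^1_{\rm loc}$ closeness and the bound $V\geq c\,d^{-1/\alpha}$. The same bound shows that $\wt V\to U$ locally uniformly as $v\to u$, and (ii) follows. Property (iii) follows from $C^1_{\rm loc}$ closeness.

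Suppose $\wt V<V$ somewhere in $D_+$. Then $\wt V<V^{t_1}$ somewhere in $D_+$, for some $t_1\in(1,\tau)$. The functions $V^t$, $t\in[t_1,\tau]$, are uniformly bounded on $\Om$, while $\wt V\to\infty$ at $\partial\Om$. So we can choose $\kappa>1$ such that $\kappa V^\tau<\wt V$ on $D_+$, and $\kappa V^t<\wt V$ on $\{U=b\}$ for all $t\in[t_1,\tau]$.

Decreasing $t$ from $\tau$, we find $W=\kappa V^t$ with $W\le\wt V$ on $D_+$, and with equality on a non-empty compact subset $K$ of the interior of $D_+$. By homogeneity,
\[
\dv DF(\nabla W)=\frac{f(\nabla W)+(\kappa^p-1)m/q}{W}.
\]
Both $W=\wt V$ and $\nabla W=\nabla\wt V$ hold on $K$. So \eqref{super} gives
\[
\dv\big(DF(\nabla W)-DF(\nabla\wt V)\big)\ge c>0
\]
in a neighborhood of $K$. Testing on $D_+$ with $(W-\wt V+\delta)_+$, for small $\delta>0$, contradicts the monotonicity of $DF$.

The same argument with $t\in[1/\tau,1)$ gives $\wt V=V$ on $D_-$. Hence $V$ is convex.
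\end{proof}

\begin{proposition}\label{all}
Every ground state is power concave.
\end{proposition}

\begin{proof}
Suppose $\cM'=\cM\setminus\cM_c$ is non-empty. By Lemma~\ref{open} it is compact, so there is $\delta>0$ such that every ground state within $L^q$ distance $\delta$ of $\cM'$ belongs to $\cM'$.

Take $\ve_k\to0$, and smooth domains $\Om_k$ with positive boundary curvature that decrease to $\overline\Om$. Extend all functions by zero. Minimize
\[
I_k(v)=\int_{\Om_k}\frac{|\nabla v|^p}p+v_+^q\,g_{\ve_k}\big(v_+^{-q/p}\nabla v\big)
\]
among those $v\in W^{1,p}_0(\Om_k)$ with $\int v_+^q=M_0$ and $\operatorname{dist}_{L^q}(v,\cM')\le\delta$. The second term is taken to be zero where $v\le0$. The integrand is $C^1$, and convex in $\nabla v$. So a minimizer $v_k$ exists, and $v_k\ge0$ since passing to the positive part preserves the constraints.

On this class, $I_k(v)=\frac1p\int|\nabla v|^p+O(\ve_k^p)$, and the elements of $\cM'$ are competitors. Hence, along a subsequence, $\int|\nabla v_k|^p\to M_0$ and $v_k$ converges in $L^q$ to a ground state $u$. By the choice of $\delta$, $u\in\cM'$.

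So the distance constraint is inactive for large $k$. Thus $v_k$ is a weak critical point of $\cE$ for the integrand \eqref{reg}, with $\ve=\ve_k$ and some multiplier $\lambda=\lambda_k$. Testing with $v_k$, as in \eqref{nehari}, gives $\lambda_k\to1/q$.

The equation for $v=v_k$ has the form $\dv\mathcal A=\mathcal B$, where
\[
|\mathcal A|\le|\nabla v|^{p-1}+Cv^{q-q/p},\qquad\mathcal A\cdot\nabla v\ge|\nabla v|^p-Cv^q,\qquad|\mathcal B|\le Cv^{q-1}.
\]
As $q<p^*$, $v_k$ is bounded and continuous on $\overline{\Om}_k$ \cite{LU}. It is positive by Harnack's inequality \cite{Tr}. The equation is then non-degenerate in $\Om_k$, so $v_k$ is smooth there \cite{LU}.

Thus $v_k$ is a solution in the sense of Section~\ref{sec:index}. It has index at most one, being a local minimizer under one constraint. By Theorem~\ref{index}, $V_k$ is convex. Hence $U$ is convex, which contradicts $u\in\cM'$.
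\end{proof}

\section{The proof of Theorem~\ref{main}.}\label{sec:proof}

Items (2) and (3) hold for every ground state, by Proposition~\ref{all} and \eqref{diffeo}. Item (4) follows from item (1). To prove item (1), suppose that $u\ne v$ are ground states. We use the notation of Proposition~\ref{match}.

\medskip
\noindent{\bf Step 1:} \emph{The set $\{G>0\}\subset\R^2$ has at most one component.}

Let $\chi\ge0$ be smooth, with $\chi(s)=0$ for $s\le0$ and $\chi(s)=s$ for $s\ge1$. Put $\zeta=\chi(U^*\circ\nabla U)$. The Jacobi function $U^*\circ\nabla U$ is negative on $\cC$ and tends to $\infty$ at $\partial\Om$. So $\zeta$ vanishes near $\cC$, and $\cJ\zeta$ is smooth with compact support in $\Om\setminus\cC$.

Given a component $O$ of $\{G>0\}$ and $\ve>0$, let
\[
H=\big(G-\ve\chi(U^*)\big)_+\mathbf 1_O,\qquad\eta=H\circ\nabla U .
\]
By \eqref{asym}, $H$ is Lipschitz with compact support. So $\eta$ is admissible in Proposition~\ref{match}, and $|\nabla\eta|\le C|D^2U|$. As $\eta=\psi-\ve\zeta$ on $\{\eta>0\}$,
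\[
Q(\eta,\eta)=Q(\psi-\ve\zeta,\eta)\le-\int U^{-m}h\eta+\ve\int U^{-m}\eta\,\cJ\zeta .
\]
As $\ve\to0$, the first term on the right decreases to a negative limit and the second tends to zero. Hence $Q(\eta,\eta)<0$ for small $\ve$.

Two components would give two such functions with $\eta_1\eta_2\equiv0$, and $Q$ would be negative definite on their span. Replace each $H$ by $H(0)+\chi_\delta\,(H-H(0))$. Here $\chi_\delta$ is a cut-off that vanishes near the origin, equals $1$ for $|\xi|\ge\delta$, and satisfies $|\nabla\chi_\delta|\le2/\delta$. The Lipschitz constants stay bounded. By \eqref{hess}, the numbers $Q(\eta_i,\eta_j)$ change by at most
\[
C\int_{\{0<|\nabla U|<\delta\}}\big(1+|D^2U|\big),
\]
which tends to zero with $\delta$.

So $Q$ is negative definite on a two-dimensional space of compactly supported Lipschitz functions that are constant near $\cC$. Along such variations of $U$, the functional $\cE$ is $C^2$. As noted in Section~\ref{sec:inv}, this contradicts the minimizing property of $u$.

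\medskip
\noindent{\bf Step 2:} \emph{Each of $\{v>u\}$, $\{v<u\}$ is connected or empty.}

Consider the open set
\[
Z=\{(x,\xi)\in\Om\times\R^2:\ \xi\cdot x-V(x)>U^*(\xi)\}.
\]
Its projection to the $\xi$-plane is $\{G>0\}$, and the fibers of this open map are convex. By Step~1, $Z$ is connected or empty. Since $U^{**}=U$, the projection of $Z$ to $\Om$ is $\{V<U\}=\{v>u\}$. Exchanging $u$ and $v$ gives the other assertion.

\medskip
\noindent{\bf Step 3:} \emph{$\nabla u=\nabla v$ a.e. on an open arc $\Gamma\subset\partial\Om$.}

By \eqref{cm}, $\nabla u(rx)$ has a limit as $r\nearrow1$ for a.e. $x\in\partial\Om$. We denote it by $\nabla u(x)$. The superlevel sets of $u$ are convex and exhaust $\Om$, so $\nabla u=-|\nabla u|\,n$ a.e. on $\partial\Om$. Therefore
\[
\lim_{r\nearrow1}\frac{(v-u)(rx)}{1-r}=\big(|\nabla v|-|\nabla u|\big)\,x\cdot n\qquad\text{for a.e. }x\in\partial\Om .
\]
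The tensor
\[
T_u=|\nabla u|^{p-2}\nabla u\otimes\nabla u-\Big(\frac{|\nabla u|^p}p-\frac{u^q}q\Big)I
\]
is bounded and continuous. It is divergence free outside $\cC$, hence weakly in $\Om$. Apply the divergence theorem to $T_u(x-y)$ on $r\Om$ and let $r\nearrow1$. This gives the Pohozaev identity
\[
\frac{p-1}p\int_{\partial\Om}|\nabla u|^p\,(x-y)\cdot n=\Big(1-\frac2p+\frac2q\Big)M_0\qquad\text{for all }y\in\R^2.
\]
The same identity holds for $v$. Step~3 now follows from Step~2 and Lemma~\ref{sign}, with $w=v-u$ and $\rho=|\nabla v|^p-|\nabla u|^p$.

\medskip
\noindent{\bf Step 4:} \emph{$u=v$ on a non-empty open subset of $\Om$.}

Choose new coordinates, centered at a point of $\Gamma$ where $\partial\Om$ is differentiable, so that locally $\Om=\{x_2>\phi(x_1)\}$ with $\phi'(0)=0$. From now on $d=x_2-\phi(x_1)$, and subscripts denote partial derivatives. Fix $k>1$ close to $1$, and put $\delta=k-1/k$. We claim that near the origin
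\begin{equation}\label{grad}
u_2\ge c\,u^\delta,\qquad v_2\ge c\,v^\delta .
\end{equation}

Let $\ell=x_2-\theta|x|$. Where $\ell>0$, $\Delta_p(\ell^k)$ is a positive multiple of
\[
(k-1)(p-1)|\nabla\ell|^2+O\big(\theta\ell/|x|\big).
\]
So $\ell^k$ is $p$-subharmonic on the cone $\{\ell>0\}$, once $\theta>0$ is fixed small enough. Near the origin $|\phi'|<\theta/2$. Hence a fixed truncation of this cone, translated to have its vertex at any nearby boundary point, lies in $\Om$ and has its circular side in a fixed compact subset of $\Om$. Comparison gives $u\ge c\,d^k$.

Together with \eqref{lip}, this shows that $u(x+(0,s))\ge2u(x)$ for $s=Cd(x)^{1/k}$. By the convexity of $U$,
\[
-U_2(x)\ge(1-2^{-1/\alpha})\,U(x)/s .
\]
Thus $u_2\ge c\,u\,d^{-1/k}\ge c\,d^\delta\ge c\,u^\delta$. The same argument applies to $v$, and \eqref{grad} is proved.

By \eqref{grad}, the level curve $\{u=s\}$ is locally a graph $x_2=X^u(x_1,s)$, for $(x_1,s)$ in a rectangle $(-r,r)\times(0,r)$. The function $X^u$ is continuous up to $s=0$, where it equals $\phi$. By \eqref{lip} and \eqref{grad},
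\begin{equation}\label{range}
\partial_sX^u\ge c,\qquad|\nabla X^u|\le Cs^{-\delta}.
\end{equation}
Since $T_u$ is divergence free, there is a Lipschitz function $\Psi^u$ on $\overline\Om$ with
\[
d\Psi^u=(T_u)_{22}\,dx_1-(T_u)_{12}\,dx_2 .
\]
In the coordinates $(x_1,s)$, this becomes
\[
\nabla\Psi^u=\Big(\frac{p-1}p|\nabla u|^p+\frac{s^q}q,\ -|\nabla u|^{p-2}u_1\Big)=J\,D\Lambda(\nabla X^u)+\Big(\frac{s^q}q,0\Big),
\]
where $\Lambda(P_1,P_2)=\frac1p(1+P_1^2)^{p/2}P_2^{1-p}$. Define $X^v$ and $\Psi^v$ in the same way.

As functions of $(x_1,s)$, the differences $w=X^v-X^u$ and $\wt w=\Psi^v-\Psi^u$ satisfy
\[
\nabla\wt w=JA\nabla w,\qquad A=\int_0^1D^2\Lambda\big(\nabla X^u+t\nabla w\big)\,dt .
\]
For $P_2>0$, the matrix $D^2\Lambda$ has positive diagonal entries and determinant $(p-1)(1+P_1^2)^{p-2}P_2^{-2p}$. So \eqref{range} gives $A>0$ and $|A|+|A^{-1}|\le Cs^{-\nu\delta}$, where $\nu$ depends only on $p$. We choose $k$ so that $(\nu+2)\delta<1$. Then $|A|+|A^{-1}|\in L^1$ and $w,\wt w\in W^{1,2}$.

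On $\{s=0\}$ we have $w=0$. By Step~3, $T_u$ and $T_v$ have the same radial limits a.e. on $\Gamma$. By dominated convergence, $\Psi^v-\Psi^u$ is constant on $\Gamma$, so we may assume that $\wt w=0$ on $\{s=0\}$ too. For $s<0$, extend $w$ and $\wt w$ by zero and $A$ by the identity. Lemma~\ref{ucp} gives $w\equiv0$, which proves Step~4.

\medskip
By Step~4 and \eqref{diffeo}, $U^*=V^*$ on a non-empty open set. By analyticity, $U^*=V^*$ on $\R^2$, and so $u=v$. This contradiction completes the proof of Theorem~\ref{main}.\qed

\begin{thebibliography}{99}

\bibitem{ALL} O. Alvarez, J.-M. Lasry and P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. 76 (1997).

\bibitem{BF} L. Brasco and G. Franzina, \emph{An overview on constrained critical points of Dirichlet integrals}, Rend. Semin. Mat. Univ. Politec. Torino 78 (2020).

\bibitem{BL} L. Brasco and E. Lindgren, \emph{Uniqueness of extremals for some sharp Poincar\'e--Sobolev constants}, Trans. Amer. Math. Soc. 376 (2023).

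\bibitem{CF} L. Caffarelli and A. Friedman, \emph{Convexity of solutions of semilinear elliptic equations}, Duke Math. J. 52 (1985).

\bibitem{CM} A. Cianchi and V. Maz'ya, \emph{Second-order two-sided estimates in nonlinear elliptic problems}, Arch. Ration. Mech. Anal. 229 (2018).

\bibitem{Da} E. N. Dancer, \emph{The effect of domain shape on the number of positive solutions of certain nonlinear equations}, J. Differential Equations 74 (1988).

\bibitem{DM} B. Daniel and P. Mira, \emph{Existence and uniqueness of constant mean curvature spheres in $\mathrm{Sol}_3$}, J. Reine Angew. Math. 685 (2013).

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{HL} R. Hynd and E. Lindgren, \emph{Extremal functions for Morrey's inequality in convex domains}, Math. Ann. 375 (2019).

\bibitem{IO} T. Idogawa and M. \^Otani, \emph{The first eigenvalues of some abstract elliptic operators}, Funkcial. Ekvac. 38 (1995).

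\bibitem{IS} T. Iwaniec and V. \v{S}ver\'ak, \emph{On mappings with integrable dilatation}, Proc. Amer. Math. Soc. 118 (1993).

\bibitem{KS} R. Kohn and P. Sternberg, \emph{Local minimisers and singular perturbations}, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989).

\bibitem{Ko} N. Korevaar, \emph{Convex solutions to nonlinear elliptic and parabolic boundary value problems}, Indiana Univ. Math. J. 32 (1983).

\bibitem{LU} O. Ladyzhenskaya and N. Ural'tseva, \emph{Linear and Quasilinear Elliptic Equations}, Academic Press, 1968.

\bibitem{LV} K.-A. Lee and J. L. V\'azquez, \emph{Parabolic approach to nonlinear elliptic eigenvalue problems}, Adv. Math. 219 (2008).

\bibitem{Lin} C.-S. Lin, \emph{Uniqueness of least energy solutions to a semilinear elliptic equation in $\R^2$}, Manuscripta Math. 84 (1994).

\bibitem{MMPR} W. H. Meeks III, P. Mira, J. P\'erez and A. Ros, \emph{Constant mean curvature spheres in homogeneous three-spheres}, arXiv:1308.2612.

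\bibitem{Sa} S. Sakaguchi, \emph{Concavity properties of solutions to some degenerate quasilinear elliptic Dirichlet problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 14 (1987).

\bibitem{To} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984).

\bibitem{Tr} N. Trudinger, \emph{On Harnack type inequalities and their application to quasilinear elliptic equations}, Comm. Pure Appl. Math. 20 (1967).

\end{thebibliography}
\end{document}
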